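\documentclass[11pt,leqno]{article}
\usepackage[margin=32mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
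\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title{Heat Kernels and Arbitrary Orbital Integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bismut's hypoelliptic Laplacian gives an exact formula, in the style of local index theory, for the semisimple orbital integrals of the heat kernel on a symmetric space. We shall extend the formula to every conjugacy class, unipotent classes included, and to the product of the heat operator with any invariant differential operator. The proof rests on uniqueness for an elliptic Cauchy problem. It uses no hypoelliptic analysis, and it includes a short proof of Bismut's formula for linear groups.
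\end{abstract}

\section{Introduction}

This paper is about a situation in which the flat model for a heat kernel gives exact answers. We shall show that on a symmetric space every orbital integral of the heat kernel, at every time, equals an orbital integral of an explicit Gaussian integral on a Lie algebra.

Getzler's proof of the index theorem \cite{Getzler} replaces a heat kernel by a model on the tangent space. Higson and Yi \cite{HY} described the replacement by a family of supertraces over the tangent groupoid that depends smoothly on the deformation parameter. As a motivation, and as a direction for further work, they pointed to Bismut's hypoelliptic Laplacian \cite{Bismut}. There the same ideas yield more than a limit of supertraces. They yield a closed formula for ordinary traces, namely the orbital integrals in the Selberg trace formula for a compact locally symmetric space.

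Bismut's method concentrates the orbital integral of an isometry $\gamma$ on the set where the displacement function of $\gamma$ is least. That set is empty unless $\gamma$ is semisimple, and his formula is confined to the semisimple case. But the other conjugacy classes enter the trace formula as soon as the locally symmetric space has cusps. We shall compute their orbital integrals.

Let $G$ be an open subgroup of the group of real points of a connected reductive algebraic group. Realize $G$ as a subgroup of $GL(d,\R)$ that is stable under transposition. Let $K$ be the group of orthogonal matrices in $G$, and let $\fg=\fk\oplus\fp$ be the Cartan decomposition. Fix an invariant symmetric form $B$ on $\fg$ that is negative on $\fk$, positive on $\fp$, and makes the two orthogonal. Write $|X|^2=B(X_\fp,X_\fp)-B(X_\fk,X_\fk)$. Let $\Omega$ be the Casimir element, let $\rho$ be a half-sum of positive roots, and put
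\[
\cL=-\Omega-B(\rho,\rho).
\]
If $(\tau,E)$ is a finite-dimensional unitary representation of $K$, then $\cL$ acts as an operator of Laplace type on the bundle $G\times_KE$ over $G/K$. The kernel of $e^{-t\cL/2}$ is an $\End(E)$-valued function on $G$, whose pointwise trace we shall denote by $f_t$.

By the Jordan decomposition, every element of $G$ is conjugate to a product of commuting factors
\[
\gamma=k\,e^a\,e^N,\qquad k\in K,\quad a\in\fp,\quad N\in\fg\ \text{nilpotent}.
\]
Put $\sigma=ke^a$. Let $Z$ and $Z_\sigma$ be the identity components of the centralizers of $k$ and $\sigma$, with Lie algebras $\fz=\fk_\fz\oplus\fp_\fz$ and $\fz_\sigma=\fk_\sigma\oplus\fp_\sigma$, and let $\fz^\perp=\fk^\perp\oplus\fp^\perp$ be the orthogonal complement of $\fz$ in $\fg$. Choose a $Z_\sigma$-invariant measure $\mu$ on the orbit of $N$ in $\fz_\sigma$. The orbital integral of a function $f$ at $\gamma$ is
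\[
\Tr^{[\gamma]}(f)=\int_{G/Z_\sigma}\int f(g\sigma e^Xg^{-1})\,d\mu(X)\,dg ,
\]
with Haar measures normalized as in Subsection~\ref{sub-kernels}.

Our formula has two ingredients. The first is the function
\begin{equation}\label{eq-amplitude}
\Phi_k(Y)=\tr\tau(ke^Y)\,
\left(\frac{j_{\fk_\fz}(Y)}{j_{\fp_\fz}(Y)}\right)^{1/2}
\left|\frac{\det(1-\Ad ke^Y)\vert_{\fk^\perp}}{\det(1-\Ad ke^Y)\vert_{\fp^\perp}}\right|^{1/2}
\end{equation}
of small $Y\in\fk_\fz$, where $j_V(Y)$ is the determinant of $\sinh(\frac12\ad Y)/(\frac12\ad Y)$ on $V$. It is built from equivariant Chern characters and $\widehat A$-forms, and it continues analytically to $i\fk_\fz$. The second is the tempered distribution
\[
\widehat\mu(Y)=\int e^{iB(X,Y)}\,d\mu(X)\qquad(Y\in\fk_\sigma),
\]
which is, up to a constant, the equivariant symplectic volume of the nilpotent orbit.

\begin{thmA}
For every $\gamma$ as above and every $t>0$,
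\[
\Tr^{[\gamma]}(f_t)=
\frac{e^{-|a|^2/2t}}{\bigl|\det(1-\Ad\sigma)\vert_{\fg/\fz_\sigma}\bigr|^{1/2}}
\int_{\fk_\sigma}\Phi_k(iY)\;\widehat\mu(Y/t)\;e^{-|Y|^2/2t}\,
\frac{dY}{(2\pi t)^{\dim(\fz_\sigma)/2}} .
\]
\end{thmA}

When $N=0$ and $\mu$ is the unit point mass, $\widehat\mu=1$ and this is Bismut's formula \cite[Thm.\ 6.1.1]{Bismut}. So the whole effect of the unipotent part of $\gamma$ is the one factor $\widehat\mu$.

Theorem~A is a special case of a more general statement. Let $P$ be any $G$-invariant differential operator on $G\times_KE$, and let $f_{P,t}$ be the trace of the kernel of $Pe^{-t\cL/2}$. The kernel of $P$ itself is a distribution supported on $K$. In Section~\ref{sec-transfer} we shall transfer it to the slice $\fz$ through the conjugacy class of $k$, where it becomes a finite sum
\[
u_P=\sum_\alpha\Phi_\alpha(X_\fk)\,\partial^\alpha\delta(X_\fp).
\]
The functions $\Phi_\alpha$ are computed from finitely many Taylor coefficients of the group law, and if $P=1$ there is only one, namely $\Phi_k$. Form the complex Gaussian $\cG_t(X)=(2\pi t)^{-\dim(\fz)/2}e^{-B(X,X)/2t}$ and the \emph{model heat kernel}
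\begin{equation}\label{eq-model}
F_t[u_P](X)=\sum_\alpha\int_{\fk_\fz}\Phi_\alpha(iY)\,(\partial^\alpha\cG_t)(X-iY)\,dY\qquad(X\in\fz).
\end{equation}
Finally put $\omega(X)=\bigl|\,j_\fz(X)\det(1-\Ad ke^X)\vert_{\fz^\perp}\bigr|^{1/2}$.

\begin{thmB}
If $\nu$ is an invariant measure on a $Z$-orbit in $\fz$ whose elements have real eigenvalues, then for every $P$ and every $t>0$,
\[
\int_{G/Z}\int\omega(X)\,f_{P,t}(g\,ke^Xg^{-1})\,d\nu(X)\,dg=\int F_t[u_P](X)\,d\nu(X).
\]
Both sides converge absolutely.
\end{thmB}

The function $\omega$ is a positive constant on the orbit, and $a+N$ has real eigenvalues. So Theorem~B covers all conjugacy classes.

The reason for the theorems is as follows. On a Cartan subgroup the Casimir becomes a constant-coefficient operator with opposite signs in the compact and split directions. In the compact directions the heat equation therefore runs backwards, and the wave equation becomes \emph{elliptic}. Hence the regular orbital integrals of the wave kernel are determined for all time by their Cauchy data, which are local. The same is true on the Lie algebra, and the Cauchy data there are the same. This is the content of Section~\ref{sec-regular}. In Section~\ref{sec-arbitrary} we shall pass to singular orbits. What makes this possible is that \eqref{eq-model} is a single function that serves for all Cartan subalgebras at once.

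Here is the earlier work closest to ours. For semisimple $\gamma$, Bismut and Shen \cite{BS} treated operators $P$ in the center of the enveloping algebra; they too begin with regular elements and use Harish-Chandra's theory. The case where $P$ is the Dirac operator is studied in \cite{BismutEta}, and see also \cite{Li}. For general $P$, Theorem~B appears to be new even when $\gamma$ is semisimple. Barbasch \cite{Barbasch} found the Fourier expansion of unipotent orbital integrals in real rank one. He and Rossmann \cite{Rossmann} studied the expression of nilpotent measures as limits of derivatives of regular orbital integrals; we shall not need to know these derivatives. Asymptotic expansions and estimates for unipotent integrals of heat kernels are used in the study of analytic torsion \cite{MM,Berland}. The exact transfer of kernels to the Lie algebra is familiar for compact groups \cite{DW}, and integration over imaginary compact directions goes back to Flensted-Jensen \cite{FJ}. Proposition~\ref{prop-flat} below is a version of the formula of Duflo, Heckman and Vergne \cite{DHV} for projections of orbits.

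\section{Transfer to the Lie Algebra}\label{sec-transfer}

In this section we shall move functions from $G$ to the slice $\fz$, and examine the model heat kernel. The data $E$, $P$ and $k$ are fixed throughout.

\subsection{Kernels on the Symmetric Space}\label{sub-kernels}

If $S$ is $G$, or a closed connected subgroup that is stable under transposition, then we give $S$ the Haar measure determined by the Riemannian measure on $S/(S\cap K)$ and the probability measure on $S\cap K$. Homogeneous spaces carry the quotient measures.

Let $\|g\|$ be the sum of the operator norms of $g$ and $g^{-1}$. A smooth function on $G$ is \emph{rapidly decreasing} if it and all its left-invariant derivatives are $O(\|g\|^{-n})$ for every $n$. A smooth function on a Euclidean space is \emph{very rapidly decreasing} if it and all its derivatives are $O(e^{-n|x|})$ for every $n$.

Sections of $G\times_KE$ are equivariant functions $s\colon G\to E$, and an invariant operator has the form $s\mapsto\int q(g^{-1}g')s(g')\,dg'$, where $q(\kappa g\kappa')=\tau(\kappa)q(g)\tau(\kappa')$ for $\kappa,\kappa'\in K$. The function $\tr q$ is invariant under conjugation by $K$. In the polar coordinates $g=e^w\kappa$, with $w\in\fp$, it is
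\begin{equation}\label{eq-polar}
\tr\bigl(q(e^w)\tau(\kappa)\bigr).
\end{equation}
For $\varphi\in C_c^\infty(\R)$, let $q_\varphi$ be the kernel of $P\int\varphi(s)\cos(s\sqrt\cL)\,ds$, and put $f_\varphi=\tr q_\varphi$. By an \emph{approximate identity} we shall mean a sequence $\varphi_n(s)=n\varphi(ns)$, with $\varphi\in C_c^\infty(\R)$ even and of integral one. The following facts are standard consequences of finite propagation speed and elliptic estimates; see \cite{CGT}.
\begin{enumerate}[\rm (i)]
\item The function $f_\varphi$ is smooth, it is zero if $\varphi$ is odd, and $f_{\varphi''}=-\cL f_\varphi$. If $\varphi$ is supported in $[-s_0,s_0]$, then $f_\varphi$ is supported where $|w|\le s_0$.
\item The map $\varphi\mapsto f_\varphi$ extends continuously from very rapidly decreasing functions on $\R$ to rapidly decreasing functions on $G$. It takes $g_t(s)=(2\pi t)^{-1/2}e^{-s^2/2t}$ to $f_{P,t}$.
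\item For an approximate identity, $q_{\varphi_n}(e^w)$ converges as a distribution on $\fp$ to the kernel $q_P(e^w)$ of $P$. This is a combination of derivatives of $\delta(w)$, and it is $\delta(w)$ itself if $P=1$.
\end{enumerate}
For (ii), cut $\varphi$ into pieces supported in intervals of length two. The kernel belonging to a piece near $s$ is supported where $|w|\le|s|+2$, and each of its derivatives is bounded by $e^{C|s|}$ times finitely many derivatives of that piece.

\subsection{The Slice Through an Elliptic Element}

Choose $0<\varepsilon<\frac14$ so that the arguments of distinct eigenvalues of the matrix $k$ differ by more than $8\varepsilon$, modulo $2\pi$. Define a $Z$-invariant open set by
\[
\cV=\{\,X\in\fz:|\operatorname{Im}\lambda|<\varepsilon\ \text{for every eigenvalue $\lambda$ of $X$}\,\}.
\]
The function $\omega$ is smooth, positive and invariant on $\cV$. An \emph{invariant cutoff} is a function $\chi$ on $\fz$ that is a smooth function of the characteristic polynomial of $X$, compactly supported in the set of polynomials whose roots satisfy $|\operatorname{Im}\lambda|<\varepsilon$.

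The closure of the orbit of any $X\in\fz$ contains a sum $\theta+b$ of commuting elements $\theta\in\fk_\fz$ and $b\in\fp_\fz$, and
\[
|X_\fp|^2-|X_\fk|^2=B(X,X)=|b|^2-|\theta|^2 .
\]
So $B(X,X)$ is bounded on the support of an invariant cutoff, and
\begin{equation}\label{eq-cone}
|X_\fk|\le|X_\fp|+C\qquad(X\in\cV).
\end{equation}

\begin{lemma}\label{lem-proper}
Suppose that the eigenvalues of $X\in\fz$ satisfy $|\operatorname{Re}\lambda|\le L$ and $|\operatorname{Im}\lambda|\le\varepsilon$. Let $v\in\fp^\perp$ and put $g=e^vke^Xe^{-v}$. Then
\[
\|e^v\|+|X|\le C\|g\|^C,
\]
where $C$ is independent of $X$ and $v$. Moreover $g\in K$ only if $v=0$ and $X\in\fk_\fz$.
\end{lemma}

\begin{proof}
For each eigenvalue $z$ of $k$, let $\Sigma_z$ be the set of all $ze^\lambda$ with $\lambda$ as in the statement. These compact sets are disjoint, and on the $z$-eigenspace of $k$ the spectrum of $ke^X$ lies in $\Sigma_z$. Define holomorphic functions near $\Sigma_z$ by $h_1(\zeta)=z$ and $h_2(\zeta)=\log(\zeta/z)$. Then
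\[
h_1(g)=e^vke^{-v}\quad\text{and}\quad h_2(g)=e^vXe^{-v}.
\]
By the Cauchy formula and Cramer's rule, $h_1(g)^{\pm1}$ and $h_2(g)$ are $O(\|g\|^{d-1})$. Since $G/K$ has nonpositive curvature, $e^vke^{-v}$ moves the base point by at least $|v-\Ad(k)v|\ge c|v|$. This bounds $|v|$ by a multiple of $1+\log\|g\|$, and the bound on $X$ follows. If $g$ is orthogonal, then $h_1(g)$ is orthogonal and $h_2(g)$ is skew. So $v=0$ and $X$ is skew.
\end{proof}

By Mostow's decomposition \cite{Mostow} (see also \cite[Sec.\ 3.4]{Bismut}), the integral of a left $K$-invariant function $h$ on $G/Z$ is $\int_{\fp^\perp}h(e^v)r(v)\,dv$. The Jacobian $r$ is smooth and even, it has at most exponential growth, and $r(0)=1$.

\begin{definition}
Let $f$ be a rapidly decreasing function on $G$ that is invariant under conjugation by $K$. Its \emph{transfer} is the function
\[
(Tf)(X)=\omega(X)\int_{\fp^\perp}f(e^vke^Xe^{-v})\,r(v)\,dv\qquad(X\in\cV).
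\]
\end{definition}

\begin{proposition}\label{prop-transfer}
If $\chi$ is an invariant cutoff, then $\chi\,Tf$ is a Schwartz function on $\fz$, and it depends continuously on $f$. If $f$ is supported in a fixed compact set, then $Tf$ is supported in a fixed bounded set. If $\nu$ is a tempered invariant measure on an orbit in $\cV$, then
\begin{equation}\label{eq-stages}
\int_{G/Z}\int\omega(X)f(g\,ke^Xg^{-1})\,d\nu(X)\,dg=\int Tf\,d\nu ,
\end{equation}
with absolute convergence.
\end{proposition}

\begin{proof}
On the support of $\chi$ the spectrum of $X$ is bounded. So by the Cauchy formula the derivatives of $e^{\pm X}$ and of $\omega$ are bounded there by polynomials in $|X|$. Lemma~\ref{lem-proper} now shows that every $X$-derivative of the integrand is $O\bigl((\|e^v\|+|X|)^{-n}\bigr)$ for every $n$. This gives the first and third assertions. The second follows from the lemma too, since a bound on $\|g\|$ gives a bound on the eigenvalues of $X$.
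\end{proof}

\subsection{Cauchy Data}

Next we shall transfer the kernel of $P$ itself.

\begin{definition}
Let $U$ be a convex open subset of a Euclidean space $V$. Denote by $\cR(U)$ the algebra of holomorphic functions on $U+iV$ that satisfy a bound $|\Phi(X+iY)|\le Ce^{C|Y|}$ for $X$ in each compact subset of $U$. If $W$ is a second Euclidean space, then a \emph{Cauchy datum} on $U\times W$ is a finite sum
\[
\sum_\alpha\Phi_\alpha(x)\,\partial^\alpha\delta(w),\qquad\Phi_\alpha\in\cR(U).
\]
\end{definition}

By the Cauchy estimates, $\cR(U)$ is closed under differentiation.

Let $u$ be a distribution conormal to, and supported on, a submanifold $\{w=0\}$. We shall say that smooth functions $u_n$ \emph{concentrate on} $u$ if they are supported in sets $|w|\le\varepsilon_n$ with $\varepsilon_n\to0$, and if they converge to $u$ in H\"ormander's space $\mathcal D'_\Gamma$, where $\Gamma$ is the conormal bundle of the submanifold \cite[Def.\ 8.2.2]{Hormander}. Convergence of this kind is preserved by multiplication by smooth functions and by pullback along maps transverse to the submanifold \cite[Thm.\ 8.2.4]{Hormander}. It is also preserved by integration over variables in which the supports are uniformly compact, since that merely restricts Fourier transforms to a subspace. By \eqref{eq-polar} and (iii), the functions $f_{\varphi_n}$ concentrate on $\tr q_P$.

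Put $U_0=\cV\cap\fk_\fz$. This is the ball of radius $\varepsilon$ for the operator norm. The following is a calculation with Taylor series, which we shall carry out in Section~\ref{sec-appendix}.

\begin{proposition}\label{prop-datum}
There is a Cauchy datum $u_P$ on $U_0\times\fp_\fz$ such that the functions $Tf_{\varphi_n}$ concentrate on $u_P$ for every approximate identity. If $P=1$, then $u_P=\Phi_k(X_\fk)\,\delta(X_\fp)$.
\end{proposition}

\subsection{The Model Heat Kernel}

Formula \eqref{eq-model} defines a smooth function $F_t[u]$ on $\fz$ for any Cauchy datum $u$ on $U_0\times\fp_\fz$. It may grow quickly along $\fk_\fz$, but it decays along orbits.

\begin{lemma}\label{lem-model}
If $\chi$ is an invariant cutoff, then $\chi F_t[u]$ is a Schwartz function. It depends continuously on the Schwartz functions $\Phi_\alpha(iY)e^{-|Y|^2/2t}$ on $\fk_\fz$.
\end{lemma}

\begin{proof}
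We have
\begin{equation}\label{eq-gaussian}
\cG_t(X-iY)=(2\pi t)^{-\dim(\fz)/2}\,e^{-B(X,X)/2t}\,e^{iB(X,Y)/t}\,e^{-|Y|^2/2t}.
\end{equation}
So each term of $F_t[u]$ is the product of $e^{-B(X,X)/2t}$, a polynomial in $X_\fp$, and a Schwartz function of $X_\fk$. On the support of $\chi$ the function $B(X,X)$ is bounded, and therefore $|X_\fp|\le|X_\fk|+C$ there.
\end{proof}

\section{Regular Orbital Integrals}\label{sec-regular}

In this section we shall prove that $Tf_{P,t}$ and $F_t[u_P]$ have the same integrals over the regular semisimple orbits with small elliptic part.

\subsection{Formulas of Harish-Chandra}

We begin by recalling some classical facts; a general reference is \cite{Varadarajan}.

Let $\fl$ be the centralizer in $\fz$ of an abelian subspace of $\fp_\fz$, and let $L$ be the corresponding connected group. Let $\fn$ be the nilradical of a parabolic subalgebra of $\fz$ with Levi factor $\fl$. The projections of $\fn$ onto the orthogonal complements of $\fl$ in $\fk_\fz$ and in $\fp_\fz$ are bijective. Since $B$ vanishes on $\fn$, they induce the same Lebesgue measure $d\eta$ on $\fn$. If $\nu$ is an $L$-invariant measure on $\fl$ and $\ad W$ is invertible on $\fn$ for almost all $W$, then
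\begin{equation}\label{eq-descent}
\int_{Z/L}\int F(\Ad_zW)\,d\nu(W)\,dz
=\int\!\int_{K\cap Z}\int_\fn\frac{F\bigl(\Ad_\kappa(W+\eta)\bigr)}{|\det\ad W\vert_\fn|}\,d\eta\,d\kappa\,d\nu(W).
\end{equation}
This comes from the decomposition $Z=(K\cap Z)\exp(\fn)L$ and the substitution $\Ad(\exp\eta')W=W+\eta$.

Now fix a Cartan subalgebra $\fh=\ft\oplus\fa$ of $\fz$, with $\ft\subseteq\fk$ and $\fa\subseteq\fp$. Every Cartan subalgebra of $\fz$ is conjugate to one like this, and is also a Cartan subalgebra of $\fg$. Put $H=\exp(\fh)$. For $X=\theta+b\in\fh\cap\cV$, regular in $\fz$, define
\[
(RF)(X)=\bigl|\det\ad X\vert_{\fz/\fh}\bigr|^{1/2}\int_{Z/H}F(\Ad_zX)\,dz .
\]
This is the integral of $F$ against a tempered measure. It follows from \eqref{eq-stages} that
\[
(RTf)(X)=\bigl|\det(1-\Ad ke^X)\vert_{\fg/\fh}\bigr|^{1/2}\int_{G/H}f(g\,ke^Xg^{-1})\,dg ,
\]
which is the normalized orbital integral of $f$ on the group.

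Denote by $\Box=\Delta_\fp-\Delta_\fk$ and $\Box_\fh=\Delta_b-\Delta_\theta$ the constant-coefficient operators that $B$ defines on $\fz$ and $\fh$. Harish-Chandra's differential equations for orbital integrals \cite{HC57a,HC57b} assert that
\begin{equation}\label{eq-radial}
R(\Box F)=\Box_\fh RF\qquad\text{and}\qquad RT(\cL f)=-\Box_\fh RTf
\end{equation}
at regular points, for compactly supported smooth $F$ and $f$.

Take $\fl$ to be the centralizer of $\fa$, and write $\fl=\fm\oplus\fa$, orthogonally. Then $\ft$ is a Cartan subalgebra of $\fm$. Put $\fp_\fm=\fp\cap\fm$, and let $r_\fm$ be the Jacobian of the Riemannian exponential map on $\fp_\fm$. Formula \eqref{eq-descent} gives
\begin{equation}\label{eq-R}
(RF)(\theta+b)=\bigl|\det\ad\theta\vert_{\fm/\ft}\bigr|^{1/2}
\int_{K\cap Z}\int_{\fp_\fm}\int_\fn F\bigl(\Ad_\kappa(e^{\ad v}\theta+b+\eta)\bigr)\,r_\fm(v)\,d\eta\,dv\,d\kappa .
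\end{equation}
Fix a connected component $U$ of the set of $\theta\in\ft\cap U_0$ that are regular in $\fm$. It is convex. Formula \eqref{eq-R} defines $RF$ on the whole of $U\times\fa$. The next lemma will also be proved in Section~\ref{sec-appendix}.

\begin{lemma}\label{lem-R}
If $F$ is smooth on $\cV$, with bounded support, then $RF$ is smooth on $U\times\fa$, and it vanishes when $|b|$ exceeds the bound. If functions $F_n$ on $\cV$ concentrate on a Cauchy datum $u=\sum\Phi_\alpha\partial^\alpha\delta$, then the functions $RF_n$ converge, as distributions, to a Cauchy datum
\[
Ru=\sum_\beta\Psi_\beta(\theta)\,\partial^\beta\delta(b)
\]
on $U\times\fa$. Each $\Psi_\beta$ is a finite sum of terms
\[
\int_{K\cap Z}c(\theta,\kappa)\,(\partial^{\alpha'}\Phi_\alpha)(\Ad_\kappa\theta)\,d\kappa ,
\]
where the coefficients $c$ belong to $\cR(U)$, uniformly in $\kappa$, and do not depend on the functions $\Phi_\alpha$.
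\end{lemma}

In particular the equations \eqref{eq-radial} hold on all of $U\times\fa$, by continuity.

\subsection{An Elliptic Cauchy Problem}

Let $\Delta$ be the \emph{Euclidean} Laplacian on $\ft\oplus\fa$, and let $e_\varphi(Y,b)$ be the convolution kernel of $\int\varphi(s)\cos(s\sqrt{-\Delta})\,ds$. If $\varphi$ is compactly supported or very rapidly decreasing, then so is $e_\varphi$, and it depends continuously on $\varphi$. For a Cauchy datum $\psi=\sum\Psi_\beta\partial^\beta\delta$ on $U\times\fa$, define
\[
W_\varphi[\psi](\theta,b)=\sum_\beta\int_\ft\Psi_\beta(\theta+iY)\,(\partial_b^\beta e_\varphi)(Y,b)\,dY .
\]

\begin{proposition}\label{prop-cauchy}
Let $\varphi\mapsto w_\varphi$ be a continuous linear map from $C_c^\infty(\R)$ to $C^\infty(U\times\fa)$ with the following properties:
\begin{enumerate}[\rm (a)]
\item $w_{\varphi''}=\Box_\fh w_\varphi$, and $w_\varphi=0$ if $\varphi$ is odd.
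\item If $\varphi$ is supported in a fixed interval, then $w_\varphi$ vanishes for $b$ outside a fixed bounded set.
\item For an approximate identity, $w_{\varphi_n}$ converges as a distribution to the Cauchy datum $\psi$.
\end{enumerate}
Then $w_\varphi=W_\varphi[\psi]$ for every $\varphi$.
\end{proposition}

\begin{proof}
The map $\varphi\mapsto W_\varphi[\psi]$ has the same three properties. Indeed $e_{\varphi''}=(\Delta_Y+\Delta_b)e_\varphi$, while $\Delta_Y$ acts as $-\Delta_\theta$ on $\Psi_\beta(\theta+iY)$, so integration by parts gives (a). Property (b) follows from finite propagation speed, and (c) from the fact that $e_{\varphi_n}\to\delta$ with shrinking supports. By subtraction we may therefore assume that $\psi=0$.

By (b) we can take the Fourier transform in $b$ and evaluate it at any real frequency $\zeta$. The result is a distribution $\widehat w(s,\theta)$ on $\R\times U$ with
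\[
\bigl(\partial_s^2+\Delta_\theta+|\zeta|^2\bigr)\widehat w=0 .
\]
This equation is elliptic, so $\widehat w$ is real-analytic. It is even in $s$, and by (c) it vanishes at $s=0$. The equation now shows that all its $s$-derivatives vanish at $s=0$. Hence $\widehat w=0$.
\end{proof}

\subsection{Comparison of the Two Heat Kernels}

We shall apply Proposition~\ref{prop-cauchy} once on the group and once on the Lie algebra.

\begin{proposition}\label{prop-curved}
At every regular point of $U\times\fa$ we have $RTf_{P,t}=W_{g_t}[Ru_P]$.
\end{proposition}

\begin{proof}
Put $w_\varphi=RTf_\varphi$. Property (a) follows from \eqref{eq-radial}. Properties (b) and (c) follow from Propositions~\ref{prop-transfer} and \ref{prop-datum} and Lemma~\ref{lem-R}. So $RTf_\varphi=W_\varphi[Ru_P]$ for compactly supported $\varphi$. At a regular point both sides are continuous on the space of very rapidly decreasing functions, in which $C_c^\infty(\R)$ is dense. So we may take $\varphi=g_t$.
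\end{proof}

Fix $\delta_0>0$ so that $U_0$ contains the closed Euclidean ball of radius $2\delta_0$.

\begin{proposition}\label{prop-flat}
Let $u$ be any Cauchy datum on $U_0\times\fp_\fz$. At every regular point $\theta+b$ of $U\times\fa$ with $|\theta|<\delta_0$ we have $RF_t[u]=W_{g_t}[Ru]$.
\end{proposition}

\begin{proof}
By linearity we may assume that $u=\Phi(X_\fk)\,\partial^\alpha\delta(X_\fp)$. Write $\langle\,,\rangle$ for the complex-bilinear extension of the Euclidean inner product on $\fk_\fz$.

Suppose first that $\Phi=e^{\langle\lambda,\cdot\rangle}$ with $\lambda\in\fk_\fz$, and call the datum $u^\lambda$. Let $e^\lambda_\varphi$ be the convolution kernel of $\int\varphi(s)\cos\bigl(s\sqrt{|\lambda|^2-\Delta_\fp}\bigr)\,ds$ on $\fp_\fz$, and put
\[
F_\varphi(X)=e^{\langle\lambda,X_\fk\rangle}\,\partial^\alpha e^\lambda_\varphi(X_\fp).
\]
Then $F_{\varphi''}=\Box F_\varphi$, and the functions $F_{\varphi_n}$ concentrate on $u^\lambda$. If $\varphi$ is compactly supported, then by \eqref{eq-cone} the function $F_\varphi$ agrees on $\cV$ with a compactly supported function. So Proposition~\ref{prop-cauchy} applies to $RF_\varphi$, and shows that $RF_\varphi=W_\varphi[Ru^\lambda]$. Using \eqref{eq-cone} again, we can extend this by continuity to $\varphi=g_t$. Evaluating the Gaussian integral \eqref{eq-model} we find that
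\[
F_t[u^\lambda](X)=e^{\langle\lambda,X_\fk\rangle-t|\lambda|^2/2}\;\partial^\alpha\Bigl((2\pi t)^{-\dim(\fp_\fz)/2}e^{-|X_\fp|^2/2t}\Bigr)=F_{g_t}(X).
\]
This proves the proposition for $u^\lambda$.

For general $\Phi$, put $\Phi_n(X)=\Phi(X)e^{\langle X,X\rangle/n}$. This has Gaussian decay in the imaginary directions. By Fourier inversion and a shift of contour,
\[
\Phi_n(X)=\int_{\fk_\fz}c_n(\lambda)\,e^{\langle\lambda,X\rangle}\,d\lambda\quad(|\operatorname{Re}X|<\delta_0),
\qquad |c_n(\lambda)|\le C_ne^{-2\delta_0|\lambda|}.
\]
We claim that the identity for $u^\lambda$ may be integrated against $c_n(\lambda)$. On the orbit of $\theta+b$ the function $B(X,X)$ is constant, and so
\[
|F_t[u^\lambda](X)|\le C\,(1+|X_\fk|)^{|\alpha|}\,e^{-|X_\fk-t\lambda|^2/2t}
\]
there. Since the measure on the orbit is tempered, the integral of the right-hand side grows at most polynomially in $\lambda$. On the other side, Lemma~\ref{lem-R} bounds the coefficients of $Ru^\lambda$ at $\theta+iY$ by a polynomial in $\lambda$ times $e^{\delta_0|\lambda|+C|Y|}$. So Fubini's theorem applies on both sides, and the proposition holds for $\Phi_n$.

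Finally let $n\to\infty$. The left-hand sides converge by Lemma~\ref{lem-model}. The right-hand sides converge by Lemma~\ref{lem-R} and dominated convergence.
\end{proof}

\section{Arbitrary Orbital Integrals}\label{sec-arbitrary}

\subsection{Singular Orbits}

Invariant measures on regular semisimple orbits in $\fz$ are tempered. So are invariant measures on nilpotent orbits, by the formula of Deligne and Ranga Rao \cite{Rao}. It follows from \eqref{eq-descent} that the same is true for every orbit whose elements have real eigenvalues.

The Fourier transform of any of these measures is a tempered invariant eigendistribution. By Harish-Chandra's regularity theorem \cite{HC65} and the accompanying estimates \cite[Part I]{Varadarajan}, it is given by an invariant function $\Theta$ whose product with every Schwartz function is integrable. The next lemma is a well-known consequence.

\begin{lemma}\label{lem-density}
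If a Schwartz function $F$ on $\fz$ has integral zero over every regular semisimple orbit, then it has integral zero over every orbit whose elements have real eigenvalues.
\end{lemma}

\begin{proof}
By the Weyl integration formula, $\int\Theta F=0$ for every $\Theta$ as above. Taking for $\Theta$ the Fourier transforms of regular semisimple orbits, we find that the inverse Fourier transform of $F$ also satisfies the hypothesis. Now apply the first sentence to that function, taking for $\Theta$ the Fourier transform of the given orbit.
\end{proof}

\begin{proof}[Proof of Theorem B]
Choose an invariant cutoff $\chi$ that equals $1$ on the given orbit. Since the eigenvalues on that orbit are real, we can arrange that $|\theta|<\delta_0$ whenever $\theta\in\fk_\fz$ and $b\in\fp_\fz$ commute and $\chi(\theta+b)\ne0$. By Proposition~\ref{prop-transfer} and Lemma~\ref{lem-model},
\[
F=\chi\cdot\bigl(Tf_{P,t}-F_t[u_P]\bigr)
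\]
is a Schwartz function. Propositions~\ref{prop-curved} and \ref{prop-flat}, applied to every $\fh$ and every $U$, show that its regular semisimple orbital integrals vanish. So $\int F\,d\nu=0$ by Lemma~\ref{lem-density}, and the theorem follows from \eqref{eq-stages}.
\end{proof}

\subsection{The Explicit Formula}

Nilpotent elements satisfy $|X_\fk|=|X_\fp|$. So the image of $\mu$ in $\fk_\sigma$ is a tempered measure, and its Fourier transform $\widehat\mu$ is well defined.

\begin{proof}[Proof of Theorem A]
Take $P=1$, write $F_t=F_t[u_P]$, and let $\nu$ be the invariant measure on the $Z$-orbit of $a+N$ given by
\[
\int F\,d\nu=\int_{Z/Z_\sigma}\int F\bigl(\Ad_z(a+X)\bigr)\,d\mu(X)\,dz .
\]
The left-hand side in Theorem~B is then $\omega(a)\Tr^{[\gamma]}(f_t)$. For the right-hand side we use \eqref{eq-descent} with $\fl=\fz_\sigma$. The function $F_t$ is invariant under $K\cap Z$, and
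\[
\omega(a)\,\bigl|\det\ad a\vert_\fn\bigr|=\bigl|\det(1-\Ad\sigma)\vert_{\fg/\fz_\sigma}\bigr|^{1/2}.
\]
Therefore
\[
\Tr^{[\gamma]}(f_t)=\bigl|\det(1-\Ad\sigma)\vert_{\fg/\fz_\sigma}\bigr|^{-1/2}\int\!\int_\fn F_t(a+X+\eta)\,d\eta\,d\mu(X).
\]
Insert \eqref{eq-gaussian}. The quadratic form $B$ has the value $|a|^2$ at $a+X+\eta$, so $\eta$ occurs only in the factor $e^{iB(\eta,Y)/t}$. By Fourier inversion, the integration over $\eta$ restricts $Y$ to $\fk_\sigma$ and contributes $(2\pi t)^{\dim(\fn)}$. Since $\dim(\fz)=\dim(\fz_\sigma)+2\dim(\fn)$, we obtain
\[
\int_\fn F_t(a+X+\eta)\,d\eta=
e^{-|a|^2/2t}\int_{\fk_\sigma}\Phi_k(iY)\,e^{iB(X,Y)/t}\,e^{-|Y|^2/2t}\,\frac{dY}{(2\pi t)^{\dim(\fz_\sigma)/2}} .
\]
Integration against $\mu$ completes the proof.
\end{proof}

\begin{remark}
Bismut writes the amplitude using the centralizer of $a$ in place of $\fg$. For $Y\in\fk_\sigma$ the two expressions agree. Indeed on the orthogonal complement of that centralizer $\ad a$ identifies the $\fk$-part with the $\fp$-part, compatibly with $k$ and $Y$, and so their contributions to \eqref{eq-amplitude} cancel.
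\end{remark}

\subsection{Examples}

\begin{example}
Let $G=SL(2,\R)$, with $B(X,Y)=2\tr(XY)$, so that $G/K$ has curvature $-1$. Let $J$ be a unit vector in $\fk$, and let $\tau(e^{yJ})=e^{ily}$. One nilpotent orbit consists of the elements $x(J+e)$, where $x>0$ and $e$ is a unit vector in $\fp$. Give it the product of $dx$ and the probability measure on the circle. Then
\[
\widehat\mu(yJ)=\pi\delta(y)-i\operatorname{p.v.}\frac1y
\qquad\text{and}\qquad
\Phi_1(iyJ)=e^{-ly}\,\frac{y/2}{\sinh(y/2)} .
\]
For the corresponding unipotent class, Theorem~A reads
\[
\Tr^{[\gamma]}(f_t)=\frac1{2\sqrt{2\pi t}}+\frac{it}{(2\pi t)^{3/2}}\int_0^\infty\frac{\sinh(ly)}{\sinh(y/2)}\,e^{-y^2/2t}\,dy .
\]
If $l$ is a positive integer, then the second term is $\frac i{2\pi}\sum_{n=1}^le^{t(n-1/2)^2/2}$. These are the exponentials that belong to the discrete series representations containing $\tau$; compare \cite{Barbasch}.
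\end{example}

\begin{example}
Let $G=Sp(2n,\R)$. For $n\ge2$ the two minimal nilpotent orbits are not induced from any proper Levi subalgebra, so descent does not reduce them to semisimple orbits. Each is the image of $\C^n\setminus\{0\}$ under a quadratic map, and $\mu$ is the image of Lebesgue measure. If $Y\in\fk=\mathfrak u(n)$ is written as $iy$, with $y$ Hermitian, then a Gaussian integral shows that $\widehat\mu(Y)$ is a constant multiple of
\[
\lim_{\epsilon\downarrow0}\det(\epsilon\pm iy)^{-1}.
\]
For trivial $E$, in terms of the eigenvalues $y_j$ of $y$,
\[
\Phi_1(iY)=\prod_{j<l}\frac{\sinh\frac12(y_j-y_l)}{\frac12(y_j-y_l)}\;\prod_{j\le l}\frac{\frac12(y_j+y_l)}{\sinh\frac12(y_j+y_l)} .
\]
\end{example}

\begin{example}\label{ex-first-order}
Let $A\colon\fp\to\End(E)$ be $K$-equivariant, and let $P=\sum A(e_j)\nabla_{e_j}$. Dirac operators are of this form. Write $\Phi_k^0$ for the function \eqref{eq-amplitude} with $E$ trivial. Then
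\[
F_t[u_P](X)=\frac1t\int_{\fk_\fz}\Phi_k^0(iY)\,
\tr\Bigl[A\Bigl(\frac{i\ad Y}{1-e^{-i\ad Y}}X_\fp\Bigr)\tau(ke^{iY})\Bigr]\cG_t(X-iY)\,dY ;
\]
see the end of Section~\ref{sec-appendix}. So Theorem~B evaluates the orbital integrals of the operators that define the eta invariant, over every conjugacy class.
\end{example}

\subsection{Final Comments}

The distribution $\widehat\mu$ is homogeneous of degree $-m$, where $2m$ is the dimension of the orbit of $N$. After the substitution $Y\mapsto\sqrt t\,Y$, Theorem~A shows that $\Tr^{[\gamma]}(f_t)$ is a constant multiple of
\[
e^{-|a|^2/2t}\;t^{(m-\dim\fp_\sigma)/2}\int_{\fk_\sigma}\Phi_k(i\sqrt t\,Y)\,\widehat\mu(Y)\,e^{-|Y|^2/2}\,dY .
\]
The last integral is a smooth function of $\sqrt t$, down to $t=0$. This is a counterpart, for every conjugacy class, of the smooth family of supertraces in \cite{HY}. Here the whole family is known, and its Taylor series can be read off from that of $\Phi_k$. It is also worth noting that $N$ enters only through the image of $\mu$ under the moment map for $K\cap Z_\sigma$. Vergne \cite{Vergne} has related that image to asymptotic multiplicities in the ring of functions on the Kostant--Sekiguchi partner of the orbit.

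We have not computed the entire geometric side of the trace formula for spaces with cusps, since that also involves Arthur's \emph{weighted} orbital integrals. These are not invariant distributions, and they do not satisfy the homogeneous equations \eqref{eq-radial}. So our argument does not apply to them as it stands.

\section{Appendix. Calculation of the Cauchy Data}\label{sec-appendix}

It remains to prove Proposition~\ref{prop-datum} and Lemma~\ref{lem-R}. Both depend on the following change of variables.

\begin{lemma}\label{lem-substitution}
Let $x(y,\xi)$, $w(y,\xi)$ and $h(y,\xi)$ be smooth near $\xi=0$, where $w$ and $\xi$ have the same dimension and $y$ ranges over a connected set. Suppose that $w(y,0)=0$ and that $J(y)=\det(\partial w/\partial\xi)(y,0)$ is nowhere zero. Then near $\xi=0$
\[
h\cdot\Phi(x)\,(\partial^\alpha\delta)(w)=\sum_{|\beta|\le|\alpha|}\Psi_\beta(y)\,\partial^\beta\delta(\xi).
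\]
Each $\Psi_\beta$ is a linear combination of derivatives of $\Phi$ at $x(y,0)$, with coefficients that are polynomials in $J^{-1}$ and in the Taylor coefficients of $x$, $w$ and $h$ at $\xi=0$. If $\alpha=0$, then $\Psi_0=h(y,0)\Phi(x(y,0))/|J(y)|$.
\end{lemma}

\begin{proof}
Pair with a test function of $\xi$, use $w$ as the variable of integration, and apply the chain rule.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-datum}]
Put $y=X_\fk\in U_0$ and $\xi=(v,X_\fp)\in\fp^\perp\times\fp_\fz$, and write
\[
g=e^vke^Xe^{-v}=e^w\kappa .
\]
At $\xi=0$ we have $w=0$ and $\kappa=ke^y$. The linear part of $w$ in $\xi$ is
\begin{equation}\label{eq-linear}
(1-\Ad ke^y)\,v+\frac{e^{\ad y}-1}{\ad y}\,X_\fp ,
\end{equation}
and its determinant is
\[
J(y)=\det(1-\Ad ke^y)\vert_{\fp^\perp}\cdot j_{\fp_\fz}(y)\ne0 .
\]
So the map $(y,\xi)\mapsto g$ is transverse to $K$. By Lemma~\ref{lem-proper} and compactness, $\xi\to0$ as $w\to0$, uniformly for $X\in\cV$. Hence the functions $Tf_{\varphi_n}$ concentrate on the distribution $u_P$ obtained by integrating
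\[
\omega(X)\,r(v)\,\tr\bigl(q_P(e^w)\tau(\kappa)\bigr)
\]
over $v$. Apply Lemma~\ref{lem-substitution}, with $h$ a matrix entry of $\omega(X)r(v)\tau(\kappa)$. To see that $u_P$ is a Cauchy datum, it suffices to show that $J^{-1}$ and the Taylor coefficients in $\xi$ of $w$, $\tau(\kappa)$ and $\omega$ all lie in $\cR(U_0)$.

The Taylor coefficients of $g$, and of its transpose $g^T=e^{-v}e^{X_\fp-y}k^{-1}e^v$, are entire functions of $y$ of exponential type. The series $gg^T$ has constant term $1$, so the same is true of the coefficients of $w=\frac12\log(gg^T)$, and then of $\kappa=e^{-w}g$. The series $\kappa e^{-y}k^{-1}$ also has constant term $1$. Applying the derivative of $\tau$ to its logarithm and exponentiating, we find that the coefficients of $\tau(\kappa)$ are entire of exponential type too. So are the coefficients of $\omega^2$.

Now let $y=y'+iy''$, with $y'\in U_0$ and $y''\in\fk_\fz$. The operator $i\ad y''$ is self-adjoint, and $\ad y'$ is skew-adjoint with norm less than $2\varepsilon$. So every eigenvalue $\lambda$ of $\ad y$ satisfies $|\operatorname{Im}\lambda|<2\varepsilon$. Every eigenvalue $z$ of $\Ad k$ on $\fz^\perp$ has argument more than $8\varepsilon$ away from zero. Therefore
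\[
|1-ze^\lambda|\ge c\qquad\text{and}\qquad\Bigl|\frac{\sinh(\lambda/2)}{\lambda/2}\Bigr|\ge c
\]
for some $c>0$. Since $\Ad k$ commutes with $\ad y$, it follows that $J(y)$ and $\omega(y)^2$ are bounded away from zero on the convex tube $U_0+i\fk_\fz$. Hence $J^{-1}$ and $\omega(y)^{\pm1}$ lie in $\cR(U_0)$, and so do all the Taylor coefficients of $\omega$.

If $P=1$, then the last assertion of Lemma~\ref{lem-substitution} gives the coefficient $\omega(y)\tr\tau(ke^y)/|J(y)|$, which is $\Phi_k(y)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-R}]
In \eqref{eq-R} put $y=(\theta,\kappa)$ and $\xi=(v,b,\eta)$. The argument of $F$ has the same eigenvalues as $\theta+b$, so it lies in $\cV$. Its components in $\fk_\fz$ and $\fp_\fz$ are
\[
x=\Ad_\kappa\bigl(\cosh(\ad v)\theta+\eta_\fk\bigr)
\qquad\text{and}\qquad
w=\Ad_\kappa\bigl(\sinh(\ad v)\theta+b+\eta_\fp\bigr).
\]
The three summands in $w$ are orthogonal. Since $\ad v$ is self-adjoint, we have $|\sinh(\ad v)\theta|\ge|[v,\theta]|$, and $\ad\theta$ is invertible on $\fp_\fm$. So $|w|\ge|b|$, and $|w|\ge c|\xi|$ for $\theta$ in a compact subset of $U$. This proves the first assertion. It also shows that the map $(y,\xi)\mapsto(x,w)$ is transverse to $\{w=0\}$, and that $RF_n$ converges to the distribution obtained by substituting $u$ into \eqref{eq-R}.

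Apply Lemma~\ref{lem-substitution} to that distribution. The Taylor coefficients of $x$ and $w$ are polynomials in $\theta$, and so is the factor $|\det\ad\theta\vert_{\fm/\ft}|^{1/2}$ on $U$. The Jacobian $J$ is a constant multiple of $\det\ad\theta\vert_{\fp_\fm}$, and hence of a product of roots of $\ft$ in $\fm$. Each root $\lambda$ is imaginary on $\ft$, so that $|\lambda(\theta+iY)|\ge|\lambda(\theta)|>0$ for $\theta\in U$ and $Y\in\ft$. Hence $J^{-1}\in\cR(U)$, and the functions $\Psi_\beta$ have the stated form.
\end{proof}

To conclude, here is the calculation for Example~\ref{ex-first-order}, where $q_P(e^w)=-\sum A(e_j)\,\partial_j\delta(w)$. The Cartan involution shows that $w$ is odd in $\xi=(v,X_\fp)$, while $\kappa$, $\omega$ and $r$ are even. So only the linear part \eqref{eq-linear} contributes, and the derivatives in the directions of $\fp^\perp$ disappear on integrating over $v$. What remains is
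\[
u_P=-\Phi_k^0(y)\sum_j\tr\bigl(A(e_j)\tau(ke^y)\bigr)\,\partial_{\Lambda e_j}\delta(X_\fp),
\qquad\Lambda=\frac{\ad y}{e^{\ad y}-1},
\]
where $e_j$ now runs over an orthonormal basis of $\fp_\fz$. Substituting this into \eqref{eq-model} gives the formula in the example.

\end{document}
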